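\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
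\newcommand{\cL}{\mathcal{L}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

\begin{document}

\title{On P\'olya's inequality and K-stability of Fano cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which asymptotically conical affine Calabi--Yau varieties satisfy P\'olya's inequality between the volume and the transfinite diameter of a compact set. The inequality holds exactly when the cone at infinity is K-semistable, and the best constant is given by the infimum of the Ding functional. Equality occurs only on K-polystable cones, where the extremal sets are the balls of Ricci-flat K\"ahler cone metrics.

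The main tool is a monotonicity theorem for the volumes of sublevel sets of plurisubharmonic functions, valid whenever the cone at infinity is klt.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\bC$.

\subsection{P\'olya's inequality on affine varieties}

A classical theorem of P\'olya \cite{Pol28} says that a compact set $K\subset \bC$ of transfinite diameter $d(K)$ has area at most $\pi d(K)^2$, with equality for discs. The transfinite diameter measures the growth of Vandermonde determinants on $K$. Its existence in $\bC^n$ was proved in \cite{Zak75}, and the theory was extended to algebraic varieties in \cite{RLV00, BB10, WN14, CM17}. Comparisons between volume and various capacities in $\bC^n$ can be found e.g.\ in \cite{BJZ05}. For circled sets, the Robin formula of \cite{Rum07} expresses the transfinite diameter as an energy on $\bP^{n-1}$, and sharp inequalities for $S^1$-invariant plurisubharmonic functions were obtained in \cite{BB14}.

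In this paper we answer the following question: on which varieties does P\'olya's inequality hold for all compact sets, with what constant, and with which extremal sets? To state the inequality on an affine variety $Y$, one needs a degree on regular functions and a volume form. Both are available when $Y$ is \emph{asymptotically conical}, that is, when $Y$ is obtained from a klt cone $C$ by adding terms of lower degree to its equations in a $\bQ$-Gorenstein way. Varieties of this kind underlie the asymptotically conical Calabi--Yau manifolds (see \cite{CH24}). Such a variety, or more generally such a pair $(Y,\Delta)$, carries a Calabi--Yau measure $\mu$, and the corresponding measure on the cone $(C,\Delta_0)$ is homogeneous of some degree $2r>0$. We refer to Definitions \ref{d-ac} and \ref{d-td} for the details. The best constant in P\'olya's inequality is
\[
\bfc(Y,\Delta):=\sup\left\{\frac{\mu(K)}{d(K)^{2r}}\ \Big|\ K\subset Y \text{ compact},\ \mu(K)>0\right\}\in (0,+\infty].
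\]

It turns out that the answer is governed by K-stability.

\begin{thm}\label{t-main}
Let $(Y,\Delta)$ be an asymptotically conical pair of dimension $n\ge 2$, with cone at infinity $(C,\Delta_0)$. Let $\bfD$ be the Ding functional of the cone.
\begin{enumerate}
\item We have $\bfc(Y,\Delta)=\exp(-\inf \bfD)$. In particular, the best constant depends only on the cone.
\item $\bfc(Y,\Delta)<+\infty$ if and only if $(C,\Delta_0)$ is K-semistable.
\item The supremum is attained if and only if $(C,\Delta_0)$ is K-polystable and there is a splitting $(Y,\Delta)\cong (C,\Delta_0)$. In this case the Calabi--Yau balls are extremal, and every extremal set is, for a suitable splitting, the union of a Calabi--Yau ball and a null set.
\end{enumerate}
\end{thm}

Here a \emph{Calabi--Yau ball} is a closed ball around the vertex for a Ricci-flat K\"ahler cone metric compatible with the grading (see \S\ref{ss-ding}). No symmetry or regularity is assumed on $K$, and both $Y$ and $C$ may have non-isolated singularities. Our degrees are integers, so irregular cones are not treated.

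When $Y=\bC^n$ the Calabi--Yau balls are the complex ellipsoids. In general the inequality may fail, and its validity is a criterion for K-semistability which involves only volumes and determinants. For hypersurfaces it reads as follows.

\begin{cor}\label{c-hyp}
Let $n\ge 2$ and let $P\in \bC[z_0,\dots,z_n]$ have degree $e\le n$. Assume that its top degree part defines a klt hypersurface $X\subset \bP^n$. Let $\mu$ be the measure on $Y=(P=0)$ given by the residue form $\mathrm{d}z/\mathrm{d}P$. Then $X$ is K-semistable if and only if there is a constant $c$ such that
\[
\mu(K)\le c\cdot d(K)^{2(n+1-e)}\qquad\text{for all compact } K\subset Y.
\]
\end{cor}

\begin{expl}
Consider the smooth threefolds $Y_k=(z_0^2+z_1^2+z_2^2+z_3^k=1)$, $k\ge 2$, with degrees proportional to $(k,k,k,2)$. The cone at infinity is K-polystable for $k\le 3$, strictly K-semistable for $k=4$ and K-unstable for $k\ge 5$ (see \cite{GMSY07, LS14, LL19}). Hence P\'olya's inequality holds on $Y_k$ if and only if $k\le 4$.
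\end{expl}

\subsection{Monotonicity of volumes}

The part of the proof that does not involve stability is a statement on plurisubharmonic (psh) functions. Let $\cL^+(Y)$ be the set of psh functions $\psi$ on $Y$ such that $\psi-\log\|\cdot\|$ is bounded, where $\|\cdot\|\ge 1$ is the weighted norm defined in \S\ref{ss-ac}.

\begin{thm}\label{t-mono}
Let $(Y,\Delta)$ be an asymptotically conical pair and let $\psi\in\cL^+(Y)$. Then the function
\[
s\longmapsto e^{-2rs}\,\mu(\{\psi<s\})
\]
is non-decreasing on $\bR$.
\end{thm}

As a consequence, the volume of a polynomial polyhedron can only increase when the lower order terms are deleted, both from its defining functions and from the equations of $Y$ (Corollary \ref{c-poly}).

\begin{rem}
The analogous quantity for Green functions with a pole in a bounded domain of $\bC^n$ was studied in \cite{BZ15}. Here the pole is at infinity. Our proof follows the method of Berndtsson and Lempert \cite{BL16}: the logarithm of a dual Bergman norm is convex by \cite{Bern06}, and a convex function on a half-line which is bounded above is monotone.
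\end{rem}

\subsection{Outline of the proof}

The proof of Theorem \ref{t-main} has four steps.

\medskip

\noindent Step 1: In Section \ref{s-td}, following \cite{Zak75, WN14}, we write $\log d(K)$ as an integral over an Okounkov body. The same body serves for $Y$ and for $C$. This yields an upper semicontinuity property of $d$ when $Y$ degenerates to $C$.

\medskip

\noindent Step 2: In Section \ref{s-mono} we prove Theorem \ref{t-mono}. We apply convexity to the norm of the functional $f\mapsto\int_E f\rd\mu$, for a fixed compact set $E$, on the Bergman spaces of the sublevel sets. Testing this functional on the constant function gives the volume bound.

\medskip

\noindent Step 3: We replace $K\subset Y$ by circled subsets of $C$, defined by the leading forms of the Chebyshev polynomials of $K$. By Step 2 the volume does not decrease, and by Step 1 the transfinite diameter does not increase in the limit. For circled sets the ratio is $e^{-\bfD}$. This gives (1). The same procedure, applied to a K-polystable degeneration of $C$, gives (2). See \S\ref{ss-best} and \S\ref{ss-finite}.

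\medskip

\noindent Step 4: An extremal set produces a function $\psi$ for which the quantity in Theorem \ref{t-mono} is constant on $(0,+\infty)$. In \S\ref{ss-equal} we apply the equality case of Berndtsson's convexity theorem on a log Fano compactification of $Y$, and obtain a vector field which splits the degree filtration.

\section{Preliminaries}

In this section, we fix the setting and state the known results that will be used.

\subsection{Notation and conventions}

For singularities of pairs we use \cite{KM98}, and for K-stability of log Fano pairs we use \cite{Xu25}. Psh functions on a normal variety are identified with their restrictions to the smooth locus. We write $\|f\|_K=\sup_K|f|$. An $m$-canonical form $\sigma=h\,(\mathrm{d}z_1\wedge\dots\wedge\mathrm{d}z_n)^{\otimes m}$ defines a measure $|\sigma|^{2/m}$, with density $|h|^{2/m}$ with respect to the Lebesgue measure and no mass on proper subvarieties. The letters $M, M'$ denote constants which may change from line to line.

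\subsection{Asymptotically conical pairs}\label{ss-ac}

A \emph{log Fano cone} is a klt pair $(C,\Delta_0)$, where $C=\Spec R$ for a graded ring $R=\bigoplus_{j\ge 0}R_j$ with $R_0=\bC$, and $\Delta_0$ is an effective $\bG_m$-invariant $\bQ$-divisor. We denote the vertex by $o$ and assume $n=\dim C\ge 2$. We also assume that the degrees occurring in $R$ have greatest common divisor $1$. This last assumption is not used in this subsection or in Section \ref{s-mono}.

\begin{defn}\label{d-ac}
An \emph{asymptotically conical pair} with cone $(C,\Delta_0)$ is given by
\begin{enumerate}
\item a normal affine variety $\cY=\Spec \cR$, where $\cR=\bigoplus_{k\ge 0}\cR_k$ and $\cR_0=\bC$, and a nonzero element $t\in\cR_1$ with $\cR/(t)=R$;
\item an effective invariant $\bQ$-divisor $\cD$ whose support does not contain $C$, such that $K_\cY+\cD$ is $\bQ$-Cartier and $\cD|_C=\Delta_0$.
\end{enumerate}
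We write $Y_t$ for the fibers of $t\colon \cY\to\bA^1$, and set $(Y,\Delta)=(Y_1,\cD|_{Y_1})$.
\end{defn}

The ring $A=\cO(Y)$ is filtered by the images $A_k\cong \cR_k$, and $A_k/A_{k-1}=R_k$. An element $f\in A_k\setminus A_{k-1}$ has \emph{degree} $k$ and \emph{leading form} $\hat f\in R_k$. A \emph{splitting} is an isomorphism of pairs $(Y,\Delta)\cong(C,\Delta_0)$ which identifies $A_k$ with $R_0\oplus\dots\oplus R_k$ and induces the identity on leading forms.

Fix homogeneous generators $x_1,\dots,x_N$ of $\cR$ of degrees $w_i>0$, one of which is $t$. They embed $\cY$ in $\bC^N$, and we put $\|x\|=\max_i|x_i|^{1/w_i}$.

Graded invertible $\cR$-modules are free. Hence for some $m>0$ the sheaf $\cO(m(K_{\cY/\bA^1}+\cD))$ has a homogeneous generator $\sigma$. Let $mr$ be its degree. The restriction of $\sigma$ to $Y_t$ defines a measure $\mu_t$, and we put $\mu=\mu_1$. For $\lambda\in\bC^*$ and $E\subset Y_t$ we have
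\begin{equation}\label{e-scale}
\mu_{\lambda t}(\lambda\cdot E)=|\lambda|^{2r}\mu_t(E).
\end{equation}
By inversion of adjunction \cite[Theorem 5.50]{KM98}, the pair $(\cY,C+\cD)$ is plt near $C$. Using the $\bG_m$-action, it is plt everywhere. So all fibers are klt and the measures $\mu_t$ are locally finite. By \eqref{e-scale} for $t=0$, this forces $r>0$. We regard each $\mu_t$ as a measure on $\cY$.

\begin{lem}\label{l-limit}
Let $\cU\subset\cY$ be open and let $\cK\subset \cY$ be compact. Then, with $t\neq 0$,
\[
\liminf_{t\to 0}\mu_t(\cU)\ge\mu_0(\cU)\qquad\text{and}\qquad \liminf_{t\to 0}\mu_t(\cK)\le \mu_0(\cK).
\]
\end{lem}

\begin{proof}
Near a smooth point of $C$ outside $\Supp\cD$, the function $t$ is a submersion and the densities of the $\mu_t$ are continuous. This gives the first inequality.

Let $\nu$ be the measure on $\cY$ obtained by integrating the $\mu_t$ against the Lebesgue measure in $t$. Let $\chi\ge 0$ be continuous with compact support. We claim that
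\begin{equation}\label{e-residue}
\lim_{\epsilon\to 0+}\frac{\epsilon}{\pi}\int_\cY\chi\,|t|^{2\epsilon-2}\rd\nu=\int_C\chi\rd\mu_0.
\end{equation}
On a log resolution of the plt pair $(\cY,C+\cD)$, the measure $|t|^{-2}\nu$ has local density $|z_0|^{-2}\prod_{i\ge 1}|z_i|^{2a_i}$, up to a smooth positive factor. Here all $a_i>-1$, and $(z_0=0)$ is the strict transform of $C$. The factor $|z_0|^{-2}$ is absent in charts which do not meet this strict transform. In the other charts $t$ is a unit times $z_0\prod_{i\ge1} z_i^{b_i}$. Since $\frac{\epsilon}{\pi}|z_0|^{2\epsilon-2}$ tends to the Dirac mass at $0$, dominated convergence shows that the limit in \eqref{e-residue} exists and is given by an absolutely continuous measure on the strict transform. This measure equals $\mu_0$ on the open set considered in the first paragraph, which proves the claim.

If $\chi\ge 1$ on $\cK$, the left hand side of \eqref{e-residue} is at least $\liminf_{t\to0}\mu_t(\cK)$. Letting $\chi$ decrease to the indicator function of $\cK$, we get the second inequality.
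\end{proof}

\begin{lem}\label{l-norms}
\begin{enumerate}
\item Let $K\subset Y$ be compact with $\mu(K)>0$. There is a constant $M$ such that for all $k$ and all $f\in A$ of degree $k$,
\[
|f(y)|\le \|f\|_K\,(M\|y\|)^k \ \ (y\in Y),\qquad |\hat f(x)|\le \|f\|_K\,(M\|x\|)^k\ \ (x\in C).
\]
\item Let $\cK\subset\cY$ be compact and let $B\subset C$ be a compact neighborhood of $o$. There is a constant $M$ such that every $h\in R_k$ has a lift $H\in\cR_k$ with $\|H\|_\cK\le M^k\|h\|_B$.
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (1) is the Bernstein--Walsh inequality. It holds because the extremal function of a non-pluripolar set is bounded above; apply \cite{GZ05} on a resolution of $\Proj\cR$. By homogeneity, the lift of $f$ to $\cR_k$ satisfies the same bound on $\cY\setminus C$, hence on $C$.

For (2) we may assume that $\cK$ is $S^1$-invariant. Restriction of holomorphic functions from $\cY$ to $C$ is a surjection of Fr\'echet spaces by Cartan's Theorem B, so it is open. Thus there are a compact set $K'\subset C$ and a constant $M'$ such that every $h$ has a holomorphic extension $H$ with $\|H\|_\cK\le M'\|h\|_{K'}$. Replace $H$ by its Fourier component of degree $k$, which lies in $\cR_k$, and note that $K'\subset\lambda\cdot B$ for some $\lambda$.
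\end{proof}

\subsection{The Ding functional}\label{ss-ding}

Let $X=\Proj R$. There are an ample $\bQ$-divisor $L$ with $R_j=H^0(X,\lfloor jL\rfloor)$ and a boundary $\Delta_X$ such that $(X,\Delta_X)$ is a log Fano pair with $-(K_X+\Delta_X)\sim_\bQ rL$ (see \cite{Kol04}). The boundary records $\Delta_0$ and the stabilizers in codimension one. The cone is called K-semistable (resp.\ K-polystable) if $(X,\Delta_X)$ is.

Let $\cP$ be the set of locally bounded psh functions $\varphi$ on $C\setminus\{o\}$ with $\varphi(\lambda\cdot x)=\varphi(x)+\log|\lambda|$. These are the bounded psh metrics on $L$, the length of $h\in R_j$ being $|h|e^{-j\varphi}$. Put $B_\varphi=\{\varphi\le 0\}\cup\{o\}$. We fix a continuous $\varphi_{\rm ref}\in\cP$ and write $B=B_{\varphi_{\rm ref}}$.

Let $\bfE$ be the Monge--Amp\`ere energy on $\cP$, normalized by $\bfE(\varphi_{\rm ref})=0$ and $\bfE(\varphi+a)=\bfE(\varphi)+a$. We set
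\begin{equation}\label{e-ding}
\bfD(\varphi)=-2r\bfE(\varphi)-\log\mu_0(B_\varphi).
\end{equation}
This is the usual Ding functional of $(X,\Delta_X)$ up to an additive constant. Indeed, over a small open subset of $X$ near a general point, write $\sigma|_C=w^{mr}h(z)(\frac{\mathrm{d}w}{w}\wedge\mathrm{d}z)^{\otimes m}$ and $\varphi=\log|w|+u(z)$, where $w$ has degree one. Integrating in $w$, we find that $\mu_0(B_\varphi)=\frac{\pi}{r}\int_X|h|^{2/m}e^{-2ru}$.

The energy $\bfE$ is continuous along monotone sequences converging almost everywhere in $\cP$ (see \cite{BBEGZ19}), hence so is $\bfD$. Every psh metric on $L$ is a decreasing limit of continuous ones \cite{CGZ13}. Therefore $\inf\bfD$ is the same whether it is taken over continuous, bounded or finite energy metrics.

\begin{thm}\label{t-ding}
\begin{enumerate}
\item \cite{BBEGZ19} The minimizers of $\bfD$ are the K\"ahler--Einstein metrics of $(X,\Delta_X)$. They are continuous.
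\item \cite{Ber16}, \cite[Theorem 1.6]{LXZ22} A K\"ahler--Einstein metric exists if and only if $(X,\Delta_X)$ is K-polystable.
\item \cite{Ber16} If $\bfD$ is bounded below, then $(X,\Delta_X)$ is K-semistable.
\end{enumerate}
\end{thm}

If $\varphi$ is K\"ahler--Einstein, then $e^{2r\varphi/n}$ is the potential of a Ricci-flat K\"ahler cone metric on $(C,\Delta_0)$. In this case we call $B_\varphi$ a \emph{Calabi--Yau ball}.

\subsection{Two analytic theorems}

We will use the Ohsawa--Takegoshi theorem with optimal constant in the following form.

\begin{thm}[\cite{Blo13, GZ15}]\label{t-ot}
Let $Z$ be a Stein manifold with a nowhere vanishing holomorphic $m$-canonical form $\sigma$, and let $\mu=|\sigma|^{2/m}$. Let $D\subset\bC$ be a disc with center $\tau_0$, and let $W\subset Z\times D$ be a Stein open set with slices $W_\tau$. Then every holomorphic $f\in L^2(W_{\tau_0},\mu)$ has a holomorphic extension $F$ to $W$ such that the average over $\tau \in D$ of $\int_{W_\tau}|F(\cdot,\tau)|^2\rd\mu$ is at most $\int_{W_{\tau_0}}|f|^2\rd\mu$.
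\end{thm}

Here functions are viewed as top degree forms with values in $-K_Z$, to which $\sigma$ gives a flat metric. We also need the equality case of Berndtsson's convexity theorem.

\begin{thm}[{\cite{Bern15}, \cite[Theorem 11.1 and proof of Theorem 5.1]{BBEGZ19}}]\label{t-bern}
Let $(Z,\Delta_Z)$ be a log Fano pair. Let $u_\tau$, $0<\re\tau<1$, be uniformly bounded metrics on $-(K_Z+\Delta_Z)$ which are jointly psh, depend only on $\re\tau$, and are uniformly Lipschitz in $\tau$. Assume that $\log\int_Z e^{-u_\tau}$ is an affine function of $\re\tau$. Then there is a one-parameter subgroup $(g_\tau)_{\tau\in\bC}$ of $\Aut^0(Z,\Delta_Z)$ such that $g_\tau^*\,dd^cu_{s+\tau}=dd^cu_s$ whenever $s, s+\tau\in(0,1)$.
\end{thm}

\section{Transfinite diameter}\label{s-td}

In this section, we define the transfinite diameter on all fibers $Y_t$ at once and prove its semicontinuity. The method is that of \cite{Zak75, WN14}.

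\subsection{Chebyshev constants}\label{ss-cheb}

\begin{defn}\label{d-td}
Let $e_1,\dots,e_{N_k}\in\cR$ be homogeneous lifts of a homogeneous basis of $R_0\oplus\dots\oplus R_k$, and let $l_k=\sum_i\deg e_i$. For a compact set $K\subset Y_t$, put
\[
V_k(K)=\sup_{y_1,\dots,y_{N_k}\in K}\big|\det(e_i(y_j))\big|,\qquad d(K)=\limsup_{k\to\infty}\left(\frac{V_k(K)}{V_k(B)}\right)^{1/l_k}.
\]
\end{defn}

A change of lifts is unipotent on each fiber, and a change of basis cancels in the quotient. So $d$ is well defined, $d(B)=1$ and $d(\lambda\cdot K)=|\lambda|\,d(K)$. On $\bC^n$ it is a constant multiple of the classical transfinite diameter.

A \emph{chart} consists of algebraic local coordinates $z_1,\dots,z_{n-1}$ at a smooth point of a birational model of $X$, together with a degree one element $w$ of the fraction field of $R$, such that $h/w^j$ is regular at that point for all $h\in R_j$. Fix a chart. If $\gamma z^\alpha$ is the lexicographically lowest term of $h/w^j$, we say that $h$ has \emph{exponent} $a=(j,\alpha)$, and that $h$ is \emph{monic} if $\gamma=1$. We write $|a|=j$.

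The exponents form a semigroup $\Gamma\subset\bN^n$ which generates $\bZ^n$, and there are $\dim R_j$ exponents with $|a|=j$. The closure $\Sigma$ of the set of all $\alpha/j$ is a convex body in $\bR^{n-1}$. For any compact $\Sigma'\subset\Sigma^\circ$ and $j\gg0$, every lattice point $\alpha\in j\Sigma'$ satisfies $(j,\alpha)\in\Gamma$ (see \cite{KK12}).

We extend these notions to regular functions on $Y_t$ by taking leading forms. For $t\neq0$ the leading form is the class in $R$ of the homogeneous lift of least degree, and for $t=0$ it is the component of top degree. Order $\Gamma$ first by increasing $j$ and then by decreasing $\alpha$. The following property holds.
\begin{itemize}
\item[$(*)$] A product of monic functions is monic, and exponents add. The functions of exponent less than $a$, together with $0$, form a vector space, and the monic functions of exponent $a$ form a coset of it.
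\end{itemize}
For a compact set $K\subset Y_t$ of positive measure, define
\[
F_K(a)=\log\min\{\|f\|_K\mid f \text{ is monic of exponent } a\}\qquad(a\in\Gamma).
\]
By $(*)$, the function $F_K$ is subadditive. If $K\subset C$ is $S^1$-invariant, averaging shows that the minimum is attained by a homogeneous $f$.

\begin{lem}\label{l-zak}
If the basis in Definition \ref{d-td} consists of monic elements with distinct exponents, then
\[
\sum_{|a|\le k}F_K(a)\le\log V_k(K)\le\sum_{|a|\le k}F_K(a)+\log N_k!.
\]
\end{lem}

\begin{proof}
Order the basis by increasing exponents $a_i$, and let $V^{(i)}$ be the maximal determinant formed from its first $i$ elements. Fix $i-1$ points realizing $V^{(i-1)}$. As a function of the last point, the determinant of size $i$ is a monic function of exponent $a_i$ times a number of modulus $V^{(i-1)}$. Hence $V^{(i)}\ge e^{F_K(a_i)}V^{(i-1)}$, which gives the first inequality. For the second, replace each $e_i$ by a monic function of least norm with the same exponent. This does not change the determinant, which we then expand.
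\end{proof}

\subsection{Semicontinuity}

A chart gives a holomorphic map from a small closed polydisc to $C$, under which $h\in R_j$ pulls back to $h/w^j$. By the Cauchy estimates, $F_B(a)\ge -M|a|$. We call a subadditive function $F\colon\Gamma\to\bR$ \emph{admissible} if $|F(a)-F_B(a)|\le M|a|$ for some $M$.

Let $F$ be admissible. By \cite[Theorem 3.1]{WN14}, there is a convex function $c_F$ on $\Sigma^\circ$ such that $F(j,\alpha)/j\to c_F(\theta)$ whenever $j\to\infty$ and $\alpha/j\to\theta\in\Sigma^\circ$. Subadditivity gives
\begin{equation}\label{e-sub}
c_F(\alpha/j)\le F(j,\alpha)/j\qquad\text{if }\alpha/j\in\Sigma^\circ.
\end{equation}
The difference $c_F-c_{F_B}$ is bounded, and we denote its average over $\Sigma$ by $\bfI(F)$. The convergence to $c_F$ is uniform on compact subsets of $\Sigma^\circ$, and the points $\alpha/j$ become equidistributed in $\Sigma$. Therefore
\begin{equation}\label{e-sum}
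\bfI(F)=\lim_{k\to\infty}\frac{1}{l_k}\sum_{|a|\le k}\big(F(a)-F_B(a)\big).
\end{equation}

\begin{prop}\label{p-td}
\begin{enumerate}
\item Let $K\subset Y_t$ be compact of positive measure. Then $F_K$ is admissible and $\log d(K)=\bfI(F_K)$. The upper bound $F_K(a)\le F_B(a)+M|a|$ is uniform for $K$ in a fixed compact subset of $\cY$.
\item If $\varphi\in\cP$ is continuous, then $d(B_\varphi)=e^{-\bfE(\varphi)}$. Consequently,
\begin{equation}\label{e-ratio}
\mu_0(B_\varphi)=e^{-\bfD(\varphi)}\,d(B_\varphi)^{2r}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The uniform upper bound follows from Lemma \ref{l-norms}(2). The lower bound follows from Lemma \ref{l-norms}(1), after scaling if $t\neq0$, and applied to the product family $C\times\bA^1$ if $t=0$. Since $\log N_k!=o(l_k)$, the formula in (1) follows from Lemma \ref{l-zak} and \eqref{e-sum}.

As $d$ does not depend on the chart, for (2) we may use a chart at a general point of $X$. For $h\in R_j$ we have $\|h\|_{B_\varphi}=\sup_X|h|e^{-j\varphi}$. Restricting to degrees $j$ for which $jL$ is Cartier, we see that $c_{F_{B_\varphi}}$ is, up to normalization, the Chebyshev transform of the metric $\varphi$ on a resolution of $X$. The main theorem of \cite{WN14} expresses the energy as the integral of the difference of Chebyshev transforms. In our normalization it says $\bfI(F_{B_\varphi})=-\bfE(\varphi)$. Then \eqref{e-ratio} follows from \eqref{e-ding}.
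\end{proof}

\begin{lem}\label{l-usc}
Let $F$ and $F_i$ $(i\in\bN)$ be admissible. Assume that $F_i(a)\le F_B(a)+M|a|$ with $M$ independent of $i$, and that $\limsup_iF_i(a)\le F(a)$ for each $a\in\Gamma$. Then $\limsup_i\bfI(F_i)\le\bfI(F)$.
\end{lem}

\begin{proof}
The function $c=\limsup_ic_{F_i}$ is convex, with values in $[-\infty,+\infty)$. Let $a=(j,\alpha)\in\Gamma$ with $\theta=\alpha/j\in\Sigma^\circ$. By \eqref{e-sub}, $c(\theta)\le F(pa)/(pj)$ for all $p\ge1$, so $c(\theta)\le c_F(\theta)$. Every point of $\Sigma^\circ$ lies in arbitrarily small simplices with vertices of this form, and $c_F$ is continuous. Hence $c\le c_F$. The functions $c_{F_i}-c_{F_B}$ are bounded above by $M$, so Fatou's lemma applies.
\end{proof}

\section{Monotonicity of volumes}\label{s-mono}

In this section, we prove Theorem \ref{t-mono}. Let $\psi\in\cL^+(Y)$. Fix a smooth dense affine open set $Y^\circ\subset Y\setminus\Supp\Delta$, and put $\Omega_s=Y^\circ\cap\{\psi<s\}$. Let $\cH_s$ be the Hilbert space of holomorphic functions in $L^2(\Omega_s,\mu)$, with norm $\|\cdot\|_s$. It contains the constants, as $\Omega_s$ is relatively compact in $Y$.

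\subsection{A uniform mean value inequality}

\begin{lem}\label{l-mean}
Let $E\subset Y^\circ$ be compact. There is a constant $M$ such that
\[
\sup_E|f|^2\le Me^{-2rs}\|f\|_s^2\qquad\text{for all }s\gg0\text{ and }f\in\cH_s.
\]
\end{lem}

\begin{proof}
Let $\omega$ be the Euclidean K\"ahler form of $\bC^N$. For $I\subset\{1,\dots,N\}$ with $n$ elements, $(\mathrm{d}x_I)^{\otimes m}$ is a section of $\cO(m(K_{\cY/\bA^1}+\cD))$ on the smooth locus of the morphism $t$, since $\cD$ is effective. The complement of this locus has codimension at least two, so $(\mathrm{d}x_I)^{\otimes m}=h_I\sigma$ with $h_I\in\cR$. It follows that
\begin{equation}\label{e-dominate}
\omega^n|_{Y_t}\le M\mu_t\qquad\text{on }\{\|x\|<1\},
\end{equation}
with $M$ independent of $t$.

Choose $b$ with $\psi\le\log\|\cdot\|+b$. Put $\lambda=e^{b-s}$ and $U=\{y\in Y\mid\|y\|<\lambda^{-1}\}$, so that $U\cap Y^\circ\subset\Omega_s$. On the smooth locus of $Y$, the measure $\mu$ locally dominates a smooth volume form. Hence $f$ extends holomorphically to the smooth locus of $U$, and then to $U$ by normality. The function $g(x)=f(\lambda^{-1}\cdot x)$ is thus holomorphic on the intersection of $Y_\lambda$ with the unit polydisc.

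For $s\gg0$, the set $\lambda\cdot E$ lies in the Euclidean ball of radius $\frac14$ around $0$. Let $p\in\lambda\cdot E$. Lelong's sub-mean value inequality on analytic sets (see \cite[Chapter III]{Dem12}) gives
\[
|g(p)|^2\le M'\int_{Y_\lambda\cap\{|x-p|<1/2\}}|g|^2\,\omega^n,
\]
where $M'$ depends only on $n$. By \eqref{e-dominate} and \eqref{e-scale}, the right hand side is at most $MM'\lambda^{2r}\|f\|_s^2$.
\end{proof}

\subsection{Dual Bergman norms}

\begin{proof}[Proof of Theorem \ref{t-mono}]
Fix $s_0$ with $\Omega_{s_0}\neq\emptyset$, and a compact set $E\subset\Omega_{s_0}$ with $\mu(E)>0$. Let $\xi(f)=\int_Ef\rd\mu$. For $s\ge s_0$, put
\[
h(s)=\log\sup\{|\xi(f)|^2\mid f\in\cH_s,\ \|f\|_s\le1\}.
\]
This is a non-increasing function. Testing on $f=1$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{e-two}
\frac{\mu(E)^2}{\mu(\Omega_s)}\le e^{h(s)}\le\mu(E).
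\end{equation}

We claim that $h$ is convex on $(s_0,+\infty)$. This is a case of Berndtsson's theorem, and we derive it from Theorem \ref{t-ot} as in \cite{GZ15}. Let $D\subset\{\re\tau>s_0\}$ be a disc with real center $s$. The set
\[
W=\{(y,\tau)\in Y^\circ\times D\mid\psi(y)<\re\tau\}
\]
is a sublevel set of a psh function on a Stein manifold, so it is Stein. Take $f\in\cH_s$ of norm one with $|\xi(f)|^2=e^{h(s)}$. Let $F$ be its extension from Theorem \ref{t-ot}, and write $F_\tau=F(\cdot,\tau)$. The function $\xi(F_\tau)$ is holomorphic on $D$. Denoting averages over $D$ by $\mathrm{av}$, we obtain
\[
h(s)\le\mathrm{av}\,\log|\xi(F_\tau)|^2\le\mathrm{av}\,h(\re\tau)+\mathrm{av}\,\log\|F_\tau\|^2_{\re\tau}\le\mathrm{av}\,h(\re\tau),
\]
where the last step is Jensen's inequality. The locally bounded function $h(\re\tau)$ therefore has the sub-mean value property. So the mollifications of $h$ are convex, and $h$ agrees almost everywhere with a convex function. As $h$ is monotone, it agrees with that function everywhere. This proves the claim.

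By Lemma \ref{l-mean}, the convex function $h(s)+2rs$ is bounded above as $s\to+\infty$. Hence it is non-increasing. Together with \eqref{e-two}, this gives
\[
\frac{\mu(E)^2}{\mu(\Omega_s)}\,e^{2rs}\le e^{h(s)+2rs}\le\mu(E)\,e^{2rs_0}\qquad(s>s_0).
\]
Thus $e^{-2rs}\mu(\Omega_s)\ge e^{-2rs_0}\mu(E)$. It remains to let $E$ exhaust $\Omega_{s_0}$.
\end{proof}

\begin{cor}\label{c-poly}
Let $f_1,\dots,f_p\in A$ have degrees $k_i>0$, and assume that $o$ is the only common zero of their leading forms. Put $\psi=\max_i\frac{1}{k_i}\log|f_i|$. Then for all $s\in\bR$,
\[
e^{-2rs}\mu(\{\psi\le s\})\le\mu_0\big(\{x\in C\mid|\hat f_i(x)|\le1\text{ for all }i\}\big).
\]
\end{cor}

\begin{proof}
Let $F_i\in\cR_{k_i}$ be the lift of $f_i$. The only common zero of $t$ and the $F_i$ is $o$. So $\max(\psi,b)\in\cL^+(Y)$ for every $b\in\bR$, and
\[
\cK=\{x\in\cY\mid|t|\le1,\ |F_i|\le1\text{ for all }i\}
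\]
is compact. By Theorem \ref{t-mono}, the function $v(s)=e^{-2rs}\mu(\{\psi\le s\})$ is non-decreasing. By \eqref{e-scale}, $\mu_t(\cK)=v(-\log|t|)$ for $0<|t|\le 1$. Lemma \ref{l-limit} now gives $\lim_{s\to+\infty}v(s)\le\mu_0(\cK)$.
\end{proof}

\section{P\'olya's inequality}

In this section, we combine the results of the previous two sections to prove Theorem \ref{t-main}.

\subsection{The best constant}\label{ss-best}

Let $K\subset Y$ be compact with $\mu(K)>0$. For each nonzero $a\in\Gamma$, take a monic function of exponent $a$ with least norm on $K$, and rescale it to a function $f_a$ with $\|f_a\|_K=1$. Put
\begin{equation}\label{e-potentials}
\psi_k=\max_{0<|a|\le k}\frac{1}{|a|}\log|f_a|,\qquad\varphi_k=\max_{0<|a|\le k}\frac{1}{|a|}\log|\hat f_a|.
\end{equation}
The forms $\hat f_a$ with $|a|=j$ are a basis of $R_j$. So for $k\gg0$ the $\varphi_k$ form an increasing sequence of continuous elements of $\cP$.

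\begin{lem}\label{l-sym}
For $k\gg0$ we have $\mu(K)\le\mu_0(B_{\varphi_k})$. Moreover, $\limsup_kd(B_{\varphi_k})\le d(K)$.
\end{lem}

\begin{proof}
Since $K\subset\{\psi_k\le0\}$, the first statement follows from Corollary \ref{c-poly}. If $0<|a|\le k$, the form $e^{F_K(a)}\hat f_a$ is monic of exponent $a$, and it is bounded by $e^{F_K(a)}$ on $B_{\varphi_k}$. Thus $F_{B_{\varphi_k}}(a)\le F_K(a)$. As the sets $B_{\varphi_k}$ decrease, Proposition \ref{p-td}(1) and Lemma \ref{l-usc} give the second statement.
\end{proof}

\begin{prop}\label{p-best}
We have $\bfc(Y,\Delta)=\exp(-\inf\bfD)$.
\end{prop}

\begin{proof}
By Lemma \ref{l-sym} and \eqref{e-ratio}, $\mu(K)\le e^{-\inf\bfD}d(B_{\varphi_k})^{2r}$. Letting $k\to\infty$, we obtain $\bfc(Y,\Delta)\le e^{-\inf\bfD}$.

Conversely, let $\varphi\in\cP$ be continuous. Let $\cU_i$ be the open $\frac1i$-neighborhood of $B_\varphi$ in $\cY\subset\bC^N$. By Lemma \ref{l-limit}, there is $t_i\neq0$ such that $K_i=\overline{\cU_i}\cap Y_{t_i}$ satisfies $\mu_{t_i}(K_i)\ge\mu_0(B_\varphi)-\frac1i$. Given $a\in\Gamma$, take a homogeneous monic element of exponent $a$ with least norm on $B_\varphi$, and lift it to $\cR_{|a|}$. Restricting this lift to $K_i$ shows that $\limsup_iF_{K_i}(a)\le F_{B_\varphi}(a)$. By Proposition \ref{p-td}(1) and Lemma \ref{l-usc}, $\limsup_id(K_i)\le d(B_\varphi)$.

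The ratio $\mu/d^{2r}$ takes the same value on $K_i$ and on $t_i^{-1}\cdot K_i\subset Y$. Hence $\bfc(Y,\Delta)\ge e^{-\bfD(\varphi)}$ by \eqref{e-ratio}. We conclude by taking the supremum over $\varphi$.
\end{proof}

\subsection{Finiteness}\label{ss-finite}

The next statement was proved for Fano manifolds in \cite{Li17}; see \cite{AB24} for singular Fano varieties. We include a proof for pairs, as it is another application of the argument above.

\begin{prop}\label{p-bounded}
If $(X,\Delta_X)$ is K-semistable, then $\bfD$ is bounded below.
\end{prop}

\begin{proof}
By Theorem \ref{t-ding}, we may assume that $(X,\Delta_X)$ is not K-polystable. By \cite[Theorem 1.3]{LWX21}, there is a special test configuration $(\cX,\Delta_\cX)\to\bA^1$ whose central fiber $(X',\Delta_{X'})$ is K-polystable. The $\bG_m$-action on $X'$ is nontrivial. The statement depends only on $(X,\Delta_X)$, so we may take $L=-q(K_X+\Delta_X)$ with $q$ sufficiently divisible. Then $r=1/q$. Consider
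\[
\cS=\bigoplus_{j\ge0}H^0\big(\cX,-jq(K_{\cX/\bA^1}+\Delta_\cX)\big).
\]
This ring is graded by pairs $(j,\ell)$, where $\ell$ is the weight and the coordinate $t$ has bidegree $(0,-1)$. We have $\cS/(t-1)=R$, and $R'=\cS/(t)$ is the ring of the cone $C'$ over $X'$. For an integer $b\gg0$, the grading by $bj-\ell$ makes $(C,\Delta_0)$ an asymptotically conical pair with cone $C'$, to which \S\ref{ss-ac} and Section \ref{s-mono} apply. The units of $R$ are constant, so we may assume that the resulting measure on $C$ is $\mu_0$. Let $\mu'$ be the measure on $C'$. The leading form of a nonzero $f\in R_j$ lies in some $R'_{j,\ell}$, and we denote it by $\mathrm{in}(f)$. Note that $|\ell|\le Mj$, as $R'$ is finitely generated.

We define the transfinite diameter $d'$ on $C'$ using the grading by $j$ and a reference set $B'$ which is invariant under $(S^1)^2$. Write $\bC(X')=\bC(Z)(z_1)$, where $\bC(Z)$ is the field of invariants and $z_1$ is an eigenfunction of positive weight. Choose a chart for $R'$ at a general point of $\{0\}\times Z\subset\bA^1\times Z$, with first coordinate $z_1$, the other coordinates from $Z$, and $w$ bihomogeneous. Let $\Gamma'$ be its semigroup. For fixed $j$, the exponent of $z_1$ on $R'_{j,\ell}$ is a strictly increasing function of $\ell$. Hence, if we give $f\in R_j$ the exponent and leading coefficient of $\mathrm{in}(f)$, property $(*)$ holds on $R$.

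For an $S^1$-invariant compact neighborhood $K\subset C$ of $o$, let $F'_K\colon\Gamma'\to\bR$ be defined as $F_K$ was, using this notion of monic functions. It is admissible with respect to $F_{B'}$. Indeed, the lower bound follows from Lemma \ref{l-norms}(1). For the upper bound, the minimum defining $F_{B'}$ is attained by a bihomogeneous element, and we lift it as in Lemma \ref{l-norms}(2), averaging over $(S^1)^2$. Lemma \ref{l-zak} uses only $(*)$, so together with \eqref{e-sum} it gives
\[
\log d(K)=\bfI(F'_K)-\bfI(F'_B).
\]

Now let $K=B_\varphi$ with $\varphi\in\cP$ continuous. Choose homogeneous $f_a$ ($a\in\Gamma'\setminus\{0\}$) with $\|f_a\|_K=1$ as in \S\ref{ss-best}, and put $\varphi'_k=\max_{0<|a|\le k}\frac{1}{|a|}\log|\mathrm{in}(f_a)|$. The proof of Lemma \ref{l-sym} gives
\[
\mu_0(K)\le\mu'(B_{\varphi'_k})\quad(k\gg0),\qquad\limsup_k\log d'(B_{\varphi'_k})\le\bfI(F'_K).
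\]
The Ding functional $\bfD'$ of $C'$ is bounded below by Theorem \ref{t-ding}. Applying \eqref{e-ratio} on $C'$, where again $r=1/q$, we get
\[
\mu_0(B_\varphi)\le e^{-\inf\bfD'}\,e^{2r\bfI(F'_B)}\,d(B_\varphi)^{2r}.
\]
By \eqref{e-ratio} on $C$, this is a lower bound for $\bfD(\varphi)$ which does not depend on $\varphi$.
\end{proof}

\subsection{The equality case}\label{ss-equal}

\begin{prop}\label{p-equal}
Let $K\subset Y$ be compact with $0<\mu(K)=\bfc(Y,\Delta)\,d(K)^{2r}$. Then there are a K\"ahler--Einstein metric $\varphi\in\cP$ and a splitting $(Y,\Delta)\cong(C,\Delta_0)$ under which $K$ is the union of $B_\varphi$ and a null set.
\end{prop}

\begin{proof}
We use the functions \eqref{e-potentials}. By Lemma \ref{l-norms}(1), the upper semicontinuous regularizations
\[
\varphi=\big(\sup_k\varphi_k\big)^*,\qquad\psi=\big(\sup_k\max(\psi_k,0)\big)^*
\]
belong to $\cP$ and $\cL^+(Y)$ respectively. Regularization changes these functions only on null sets. In particular, $\psi=0$ almost everywhere on $K$, and $\inf_Y\psi=0$.

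\medskip

\noindent\emph{The volumes.} By Lemma \ref{l-sym}, \eqref{e-ratio} and Proposition \ref{p-best}, we have
\[
\mu(K)\le\mu_0(B_{\varphi_k})=e^{-\bfD(\varphi_k)}d(B_{\varphi_k})^{2r}\le\bfc(Y,\Delta)\,d(B_{\varphi_k})^{2r}\le\mu(K)+o(1).
\]
Thus $\bfD(\varphi_k)\to\inf\bfD$ and $\mu_0(B_{\varphi_k})\to\mu(K)$. So $\varphi$ minimizes $\bfD$ and $\mu_0(B_\varphi)=\mu(K)$. By Theorem \ref{t-ding}(1), $\varphi$ is K\"ahler--Einstein and continuous.

For $0<\epsilon<s$, Theorem \ref{t-mono} and Corollary \ref{c-poly} give
\[
e^{-2r\epsilon}\mu(K)\le e^{-2rs}\mu(\{\psi<s\})\le e^{-2rs}\mu(\{\psi_k\le s\})\le\mu_0(B_{\varphi_k}).
\]
Letting $\epsilon\to0$ and $k\to\infty$, we obtain
\begin{equation}\label{e-exact}
\mu(\{\psi<s\})=e^{2rs}\mu(K)\qquad\text{for all }s>0.
\end{equation}

\medskip

\noindent\emph{The vector field.} Let $\oY=\Proj\cR=Y\cup X$, and let $\overline{\Delta}$ be the closure of $\Delta$. Since the degrees of $R$ have greatest common divisor $1$, the $\bG_m$-action on $\cY$ is free in codimension one. Hence the quotient $(\oY,X+\overline{\Delta})$ of the plt pair $(\cY\setminus\{o\},C+\cD)$ is plt. Moreover, $A_k=H^0(\oY,kX)$, and $\sigma|_Y$ has a pole of order $m(r+1)$ along the ample divisor $X$. So $(\oY,\overline{\Delta}+\frac12X)$ is a log Fano pair, with anti-log-canonical class $(r+\frac12)X$.

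The functions $u_\tau=(2r+1)\max(\psi,\re\tau)$ define bounded metrics on this class, which are jointly psh and Lipschitz in $\tau$. Their associated measures are $e^{-u_\tau}\mu$. By \eqref{e-exact}, for real $\tau>0$,
\[
\int_Ye^{-u_\tau}\rd\mu=(2r+1)\int_\tau^\infty e^{-(2r+1)s}\mu(\{\psi<s\})\rd s=(2r+1)\,\mu(K)\,e^{-\tau}.
\]
Thus Theorem \ref{t-bern} applies and provides a one-parameter group $g_\tau$, which preserves $X$ and $\overline\Delta$. For $s,s+\tau\in(0,1)$, the function
\[
\max(\psi\circ g_\tau,s+\tau)-\max(\psi,s)
\]
is bounded and pluriharmonic on $Y$, hence constant. Comparing infima, we see that the constant is $\tau$. Letting $s\to0$ gives
\begin{equation}\label{e-flow}
\max(\psi\circ g_\tau,\tau)=\psi+\tau
\end{equation}
for $0<\tau<1$. By iteration, \eqref{e-flow} holds for all $\tau>0$.

\medskip

\noindent\emph{The splitting.} Let $\theta$ be the derivation of $A$ which generates $g_\tau$. It preserves the finite dimensional spaces $A_k$. Put $\Omega=\{\psi<1\}$. By \eqref{e-flow}, $g_\tau(\Omega)=\{\psi<1+\tau\}$. Let $f\in A$ have degree $j$. Since $\psi-\log\|\cdot\|$ is bounded and $\hat f\neq0$, there is $M>0$ with
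\[
M^{-1}e^{j\tau}\le\|f\circ g_\tau\|_\Omega\le Me^{j\tau}\qquad(\tau>0).
\]
It follows that $\theta$ is diagonalizable on each $A_k$, that its eigenvalues have integral real parts, and that $A_j$ is the sum of the eigenspaces whose eigenvalue has real part at most $j$.

Let $A^{(j)}$ be the sum of the eigenspaces whose eigenvalue has real part exactly $j$. This is a grading of $A$, and the leading form maps $A^{(j)}$ isomorphically onto $R_j$. We obtain an isomorphism $Y\cong C$. Any integral relation among the eigenvalues of $\theta$ also holds among their real parts. So the $\bG_m$-action of this grading lies in the Zariski closure of $\{g_\tau\}$, and it preserves $\Delta$. Therefore $(\cY,\cD)\cong(C,\Delta_0)\times\bA^1$, and our isomorphism is a splitting. The units on $C\times\bA^1$ are constant, so the splitting identifies $\mu$ with $\mu_0$.

\medskip

\noindent\emph{The set $K$.} Let $a\in\Gamma$ with $j=|a|>0$. Since $|f_a|\le e^{j\psi}$, equation \eqref{e-flow} gives $|e^{-j\tau}f_a\circ g_\tau|\le e^{j\psi}$. Choose $\tau_i\to+\infty$ such that $e^{\tau_i(\kappa-j)}\to1$ for all eigenvalues $\kappa$ of $\theta$ on $A^{(j)}$. Then $e^{-j\tau_i}f_a\circ g_{\tau_i}\to\hat f_a$, so $|\hat f_a|\le e^{j\psi}$. Hence $\varphi\le\psi$, and almost every point of $K$ lies in $B_\varphi$.

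As $\mu(K)=\mu_0(B_\varphi)$, the two sets agree up to a null set. The open set $\{\varphi<0\}\setminus K$ has measure zero, so it is empty. Taking closures gives $B_\varphi\subset K$.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{t-main}]
Part (1) is Proposition \ref{p-best}. Part (2) follows from (1), Proposition \ref{p-bounded} and Theorem \ref{t-ding}(3).

If the supremum is attained, Proposition \ref{p-equal} and Theorem \ref{t-ding}(2) show that the cone is K-polystable, that there is a splitting, and that the extremal set has the stated form. Conversely, a splitting identifies $\mu$ and $d$ on $Y$ with $\mu_0$ and $d$ on $C$. If moreover the cone is K-polystable, then Calabi--Yau balls exist by Theorem \ref{t-ding}(2). They are extremal by Theorem \ref{t-ding}(1), \eqref{e-ratio} and part (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-hyp}]
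Let $\cY\subset\bC^{n+2}$ be defined by the homogenization of $P$, with homogenizing variable $t$. The fiber $C$ over $t=0$ is the affine cone over the klt Fano hypersurface $X$, so it is normal and klt. Then $\cY$ is normal near $C$, hence everywhere. The residue form generates $K_{\cY/\bA^1}$ and has degree $r=n+1-e$. The statement is now Theorem \ref{t-main}(2).
\end{proof}

\end{document}
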